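\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}\newcommand{\Z}{{\bf Z}}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\begin{document}
\title{Foliated Bundles below the Bott Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\def\thefootnote{*}\footnotetext[1]{{\it Mathematics Subject
Classification} 57R32, 57R30, 32Q60, 32L05.
\newline\indent{\it Key words and phrases}: Foliated bundles,
transversally holomorphic foliations, secondary characteristic classes,
Oka--Grauert principle.}}
\begin{center}\begin{minipage}{12cm}
A{\footnotesize BSTRACT. A principal bundle which is flat along the leaves
of a foliation of codimension $q$ has no Chern--Weil classes above degree
$2q$. We prove a converse. On a manifold of dimension at most $2q+1$, closed
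or not, every bundle with connected structure group is flat along some
foliation, which may be chosen in any homotopy class of plane fields of
codimension $q\geq2$ with trivial normal bundle. The bound is sharp. We
deduce that, for compact connected structure groups, the secondary classes
of Kamber and Tondeur satisfy no universal linear relation. We also prove a
transversally holomorphic version for Haefliger structures, in which the
normal bundle is prescribed too. As a consequence, an almost complex
structure, a complex line field and finitely many complex vector bundles on
an open manifold can all be made holomorphic by one homotopy.}
\end{minipage}\end{center}

\noindent
Bott's vanishing theorem \cite{Bt} extends from normal bundles to all
foliated principal bundles \cite{Mol,KT}: in codimension $q$, the
Chern--Weil classes of degree greater than $2q$ are zero. Two questions
follow. First, is every bundle over a base of dimension at most $2q+1$
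foliated with respect to some foliation of codimension $q$? Second, the
vanishing theorem produces the secondary classes of Kamber and Tondeur
\cite{KT}. Are they linearly independent? Locally homogeneous examples show
that many of them are nonzero \cite{KT2} but, as far as we know, both
questions have remained open.

We answer the first question affirmatively, for every connected structure
group and every manifold with $q\geq2$ independent vector fields (Theorem
3.4). We answer the second affirmatively for every compact connected
structure group and every codimension (Theorem 4.1).

The holomorphic form of the first question contains the problem of
integrating almost complex structures on open manifolds. After the work of
Gromov, Landweber \cite{Ld}, Adachi \cite{Ad} and Samuelsen in low
dimensions, Qian and Tang \cite{QT} recently solved that problem. They proved
that a complex vector bundle of rank $q$ over a complex of dimension at most
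$2q-1$ is normal to a holomorphic Haefliger structure. We realize the normal
bundle together with an arbitrary second bundle, up to the optimal dimension
$2q+1$ (Theorem 5.3). This yields an Oka--Grauert principle on every open
almost complex manifold, provided that the complex structure may move in its
homotopy class, and it makes any complex line field holomorphic at the same
time (Theorem 6.1). Forstneri\v c and Slapar \cite{FS} obtained principles
of this kind by means of Stein structures, which require the handles to have
at most the middle index.

The reduction to the normalizer of a maximal torus, in Section 2, is the
argument of \cite{QT}. It is the constructions for this normalizer that are
ours. The smooth one uses a map whose fibers can be deformed into graphs.
The holomorphic one glues affine charts by exponential maps.

Our results have the following limits. In the smooth case the normal bundle
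is trivial. Theorem 4.1 does not cover noncompact groups, so it does not
settle the independence of the secondary classes of the normal bundle of a
real foliation. Theorem 6.1 says nothing about closed manifolds.

\section{Foliated bundles and their classifying spaces}

Let $q\geq1$, and let $G$ be a connected Lie group. A principal $G$-bundle
over a foliated manifold is {\em foliated} if it is given an atlas whose
transition functions are locally constant along the leaves. This amounts to
a flat partial connection along the leaves \cite{KT}. We use two \'etale
groupoids, both with the sheaf topology.

In the {\em smooth case}, $\Gamma=\Gamma_\R$ consists of the germs of smooth
maps $\R^q\to G$. A germ at $y$ is regarded as an arrow from $y$ to $y$. We
put $L=G$.

In the {\em holomorphic case}, $G$ is a complex Lie group, and
$\Gamma=\Gamma_\C$ consists of the germs, at points of $\C^q$, of the bundle
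maps
$$(z,a)\mapsto(\varphi(z),\gamma(z)a),\qquad z\in\C^q,\ a\in G,
\leqno{(1.1)}$$
where $\varphi$ is locally biholomorphic and $\gamma$ is holomorphic. We put
$L=GL(q,\C)\times G$. When $G$ is trivial, this is Haefliger's groupoid
$\Gamma^\C_q$.

Concordance classes of $\Gamma$-structures on a CW complex $X$ correspond to
homotopy classes of maps $X\to B\Gamma$ \cite{Hf}. Classifying spaces of
topological categories will be fat realizations of nerves, replaced by CW
complexes when needed. The value of $\gamma$, and the derivative of $\varphi$
in the holomorphic case, define a map
$$\nu:B\Gamma\to BL. \leqno{(1.2)}$$
It classifies the {\em underlying} $G$-bundle and, in the holomorphic case,
the normal bundle as well.

A $\Gamma$-structure on a manifold $X$ has a {\em graph} \cite{Hf}. This is
a manifold $Y\supset X$ with a foliation of codimension $q$ and a foliated
$G$-bundle, which induce the given structure on $X$. In the holomorphic case
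the codimension is complex, and the transition maps have the form (1.1). A
$\Gamma_\R$-structure consists of a continuous map $u:X\to\R^q$ and a torsor
under the sheaf $u^{-1}C^\infty(G)$. Its graph is a neighborhood of the graph
of $u$ in $X\times\R^q$.

\stm{1.1 Proposition}{In both cases, the homotopy fiber of $\nu$ is
$q$-connected.}

\pf We begin with the smooth case. We must show that $\nu$ is injective on
$\pi_k$ and surjective on $\pi_{k+1}$ for $k\leq q$.

Suppose that $u:S^k\to\R^q$ is injective on each simplex of a triangulation,
and let ${\cal P}$ be a torsor under $u^{-1}C^\infty(G)$. Then every
continuous section of the underlying bundle is homotopic to the value of a
section of ${\cal P}$. Indeed, after subdivision, ${\cal P}$ is trivial over
each simplex $s$, and its sections over $s$ are the germs of smooth maps to
$G$ along $u(s)$. Suppose that the values of a smooth germ along
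$u(\partial s)$ extend continuously over $u(s)$. By smooth approximation, the
germ extends along $u(s)$ in the same relative homotopy class. The claim
follows by induction on the skeleta.

Given a $\Gamma_\R$-structure on $S^k$, a small homotopy inside its graph
makes $u$ piecewise linear and in general position, hence injective on
simplices. If the underlying bundle is trivial, the torsor now has a section,
and the structure is null-concordant. This proves injectivity. Applied to
the trivial torsor, the claim represents any element of $\pi_kG$ by a section
of $u^{-1}C^\infty(G)$ over $S^k$. Extend $u$ to $S^{k+1}$ and use this
section as a clutching function. This proves surjectivity.

In the holomorphic case, the fiber of $B\Gamma_q^\C\to BGL(q,\C)$ is
$q$-connected, by the theorems of Landweber \cite{Ld} and Adachi \cite{Ad}.
So it is enough to prove the same injectivity and surjectivity for
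$$B\Gamma_\C\to B\Gamma^\C_q\times BG. \leqno{(1.3)}$$
The projection on the first factor has a section, given by the trivial
$G$-bundle.

Take a structure on $S^k$, $1\leq k\leq q$, with trivial image under (1.3).
Let $Y$ be its graph and $Q$ the normal bundle of the foliation of $Y$.
Consider the maps $f:S^k\to Y$ for which $df$ induces a complex monomorphism
$TS^k\otimes\C\to f^*Q$. This relation is open. It is ample, since the
forbidden values of the last partial derivative form a subspace of real
codimension at least $2$. It has a formal solution over the inclusion, since
$TS^k\otimes\C$ and $Q|_{S^k}$ are trivial. By Gromov's theorem on ample
relations \cite{EM}, the inclusion is homotopic to such a map $f$.

Extend $f$, transversally to the foliation, to a $2q$-dimensional disc bundle
$\Omega$ over $S^k$. Then $\Omega$ is a complex manifold with a holomorphic
$G$-bundle, and $S^k$ is totally real in it. The squared distance from $S^k$
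is strictly plurisubharmonic near $S^k$, so we may take $\Omega$ to be Stein.
By Grauert's theorem \cite{Gr}, the $G$-bundle is holomorphically trivial.
Our class therefore lies in the image of the section, and so it is zero.

For surjectivity, take a totally real immersion $S^k\to\C^q$ and a Stein tube
$\Omega\supset S^k$ spread over $\C^q$. By \cite{Gr}, every element of
$\pi_kG$ is represented by a holomorphic map $\Omega\to G$. Using it as a
clutching function, we see that the image of (1.3) on $\pi_{k+1}$ contains
the second factor. It contains the first because of the section. Q.e.d.

\section{Reduction to the normalizer of a torus}

Let $K$ be a maximal compact subgroup of $L$, so that $BK\simeq BL$. Let $N$
be the normalizer in $K$ of a maximal torus. The next proposition is proved
as in Sections 2 and 3 of \cite{QT}. The obstruction class is that of Klein
and Williams \cite{KW}, and a similar use of the transfer appears in
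\cite{Mi}. We refer to \cite{MS} for parametrized spectra. The relative
homology of a map means that of its mapping cylinder.

\stm{2.1 Proposition}{Suppose that there are maps $Z\to Z'\leftarrow BN$ over
$BK$ such that

i) $Z\to BK$ lifts to $B\Gamma$, up to homotopy;

ii) $H_i(Z',Z;\Z)=0$ for $i\leq2q+1$.

\noindent Then every map from a CW complex of dimension at most $2q+1$ to
$BK$ lifts to $B\Gamma$, up to homotopy.}

\pf Write $B=BK$, and replace $\nu$ by a fibration $E\to B$ with fiber $F$.
The fiberwise augmentation gives a cofiber sequence of spectra over $B$,
$${\cal R}\to\Sigma^\infty_{B,+}E\to{\bf S}\to\Sigma{\cal R},
\leqno{(2.1)}$$
where ${\bf S}$ is the constant sphere spectrum. The fiber of ${\cal R}$ is
the reduced suspension spectrum of $F$. Let ${\cal A}=\tau_{\leq2q}{\cal R}$
be the fiberwise Postnikov truncation. The composite
${\bf S}\to\Sigma{\cal A}$ defines a twisted cohomology class
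$\delta\in{\bf H}^1(B;{\cal A})$.

Let ${\cal T}\to B$ be the fibration whose fiber over $b$ consists of the
nullhomotopies of this composite at $b$. A point of $E$ lifts the unit of
${\bf S}$ in (2.1), and so gives such a nullhomotopy. This defines a map
$E\to{\cal T}$ over $B$. On a fiber, after the choice of a base point, it is
the natural map
$$F\to\Omega^\infty\tau_{\leq2q}\Sigma^\infty F.$$
By Proposition 1.1 and the Freudenthal theorem, this map is bijective on
$\pi_i$ for $i\leq2q$. Its target has no $\pi_{2q+1}$, so it is
$(2q+1)$-connected. It is therefore enough to find a section of ${\cal T}$,
that is, to show that $\delta=0$.

By i), $\delta$ vanishes on $Z$. The group ${\bf H}^1(Z',Z;{\cal A})$ has a
finite filtration whose quotients are subquotients of the groups
$H^{t+1}(Z',Z;\pi_t{\cal A})$, $t\leq2q$. The coefficients are constant
because $B$ is simply connected, so these groups vanish by ii). Thus $\delta$
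vanishes on $Z'$, and hence on $BN$.

Finally, $BN\to B$ is a bundle whose fiber is the closed manifold $K/N$, of
Euler characteristic $1$. The fiberwise transfer
${\bf S}\to\Sigma^\infty_{B,+}BN$ of \cite{BG}, followed by the augmentation,
has degree $1$ on each fiber, and so it is an equivalence. It follows that
${\bf H}^1(B;{\cal A})\to{\bf H}^1(BN;{\cal A})$ is injective. Q.e.d.

\section{Existence of smooth foliated structures}

The covering in the following proof is familiar from estimates of the
Lusternik--Schnirelmann category.

\stm{3.1 Lemma}{Let $X$ be a finite simplicial complex of dimension at most
$2q+1$. There is a continuous map $u:X\to\R^q$ such that, for every local
system ${\cal V}$ of real vector spaces, the homomorphism
$$H^2(X;{\cal V})\to H^2(X;{\cal V}\otimes u^{-1}C^\infty) \leqno{(3.1)}$$
is zero.}

\pf Let $e_0,\dots,e_q$ be the vertices of a $q$-simplex in $\R^q$. Send the
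barycenter of each $j$-simplex of $X$ to $e_{\lfloor j/2\rfloor}$, and extend
linearly on the barycentric subdivision. Then $u^{-1}(e_i)$ is spanned by the
barycenters of the simplices of dimensions $2i$ and $2i+1$, so it is a graph.
The preimage of the open star of $e_i$ deformation retracts onto this graph.
Hence $\R^q$ is covered by open sets $O$ with $H^2(u^{-1}O;{\cal V})=0$.

Put ${\cal S}={\cal V}\otimes u^{-1}C^\infty$. The sheaves $R^ju_*{\cal S}$
are $C^\infty$-modules on $\R^q$, and therefore acyclic. The Leray spectral
sequence gives
$$H^2(X;{\cal S})=H^0(\R^q;R^2u_*{\cal S}).$$
A class in the image of (3.1) corresponds to a section which vanishes on each
of the sets $O$. Q.e.d.

\stm{3.2 Theorem}{Every principal $G$-bundle over a CW complex of dimension
at most $2q+1$ underlies a $\Gamma_\R$-structure.}

\pf In Proposition 2.1 take $Z'=BN$, with a CW structure of finite type, and
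take for $Z$ its $(2q+1)$-skeleton. Condition ii) holds. To verify i), it is
enough to treat an $N$-bundle over a finite simplicial complex $X$ of
dimension at most $2q+1$.

Let $\mathfrak t$ be the Lie algebra of $N$. On a covering with contractible
intersections, write the transition functions as
$$g_{ij}=\exp(a_{ij})\,n_{ij},$$
with $a_{ij}:U_{ij}\to\mathfrak t$ continuous and $n_{ij}\in N$ constant. The
automorphisms $\mathrm{Ad}\,n_{ij}$ of $\mathfrak t$ form a cocycle, which
defines a local system ${\cal V}$. Put
$$c_{ijk}=(\check\delta a)_{ijk}
=a_{ij}+(\mathrm{Ad}\,n_{ij})a_{jk}-a_{ik}.$$
The cocycle condition for $g$ reads
$$\exp c_{ijk}=n_{ik}(n_{ij}n_{jk})^{-1}. \leqno{(3.2)}$$
So the functions $c_{ijk}$ are constant, and $c$ is a $2$-cocycle with values
in ${\cal V}$.

By Lemma 3.1, after refining the covering, $c=\check\delta b$ for a cochain
$b$ with values in ${\cal V}\otimes u^{-1}C^\infty$. By (3.2), the germs
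$\exp(b_{ij})n_{ij}$ form a cocycle, that is, a $\Gamma_\R$-structure. Let
$\bar b$ be the continuous cochain of the values of $b$. For $0\leq s\leq1$
we have $\check\delta((1-s)a+s\bar b)=c$. Hence the functions
$\exp((1-s)a_{ij}+s\bar b_{ij})n_{ij}$ define a bundle over $X\times[0,1]$,
which joins the given bundle to the underlying bundle of our structure.
Q.e.d.

To obtain a nonsingular foliation we use the relative form of Thurston's
theorem \cite{Th}. Suppose that a Haefliger structure of codimension $q\geq2$
is given on a manifold, together with an epimorphism $\Phi$ from the tangent
bundle to its normal bundle. Suppose that $\Phi$ is the differential of the
structure near a compact set $A$. Then there is a foliation which agrees with
the structure near $A$, and whose tangent bundle is homotopic to $\ker\Phi$
relative to a neighborhood of $A$.

\stm{3.3 Proposition}{Let $M$ be a manifold of dimension $m>q\geq2$, let
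$\Phi:TM\to M\times\R^q$ be an epimorphism, and let $P\to M$ underlie a
$\Gamma_\R$-structure. Then $P$ is foliated with respect to a smooth
foliation whose tangent bundle is homotopic to $\ker\Phi$.}

\pf The graph of the structure provides a smooth map $u:M\to\R^q$, a
neighborhood $Y$ of the graph of $u$, and an open covering $\{U_i\}$ of $M$.
It also provides a smooth $G$-valued cocycle $\gamma_{ij}(x,y)$ on the sets
$Y\cap(U_{ij}\times\R^q)$, which is locally independent of $x$. Triangulate
$M$ so that every simplex lies in some $U_i$, and let $A$ be the
$(m-1)$-skeleton.

Apply the holonomic approximation theorem \cite{EM} to the section $(u,\Phi)$
of the bundle of $1$-jets. After a $C^0$-small isotopy of the triangulation,
we obtain a smooth map $v$ near $A$, with $v$ close to $u$ and $dv$ close to
$\Phi$. Extend $v$ to $M$, keeping it close to $u$. The cocycle
$\gamma_{ij}(x,v(x))$ defines a bundle isomorphic to $P$. Moreover, $\Phi$ is
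homotopic to an epimorphism which equals $dv$ near $A$.

Now apply Thurston's theorem to each $m$-simplex, relative to its boundary,
with the Haefliger structure defined by $v$. We obtain a foliation ${\cal F}$
in the required homotopy class, which is defined by $v$ near $A$.

Let $\nabla^i$ be the flat connection of the $i$-th trivialization. Near $A$
the transition functions are locally constant along ${\cal F}$. So the
$\nabla^i$ restrict there to one and the same partial connection along
${\cal F}$. Extend it over each $m$-simplex by the restriction of one
$\nabla^i$ whose domain contains that simplex. The result is a flat partial
connection on $P$. Q.e.d.

Theorem 3.2 and Proposition 3.3 give

\stm{3.4 Theorem}{Let $M$ be a manifold of dimension $m$, with
$2\leq q<m\leq2q+1$. Let $D\subset TM$ be a plane field of codimension $q$
with trivial normal bundle, and let $P\to M$ be any principal bundle whose
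structure group is a connected Lie group. Then $D$ is homotopic to the
tangent bundle of a smooth foliation along whose leaves $P$ is flat.}

The bound cannot be improved. For $m\geq2q+2$, the torus $T^m$ carries a
circle bundle with $c_1^{q+1}\neq0$. By the vanishing theorem, this bundle is
not foliated in codimension $q$.

\section{The secondary characteristic classes}

Let $\mathfrak g$ be the Lie algebra of $G$. Denote by $W(\mathfrak g)_q$ the
quotient of the Weil algebra
$\Lambda\mathfrak g^*\otimes\mathrm{Sym}\,\mathfrak g^*$ by the ideal
generated by $\mathrm{Sym}^{q+1}\mathfrak g^*$. For a closed subgroup $H$,
let $W(\mathfrak g,H)_q$ be its $H$-basic subalgebra.

If $P\to M$ is foliated in codimension $q$, any connection which extends the
partial connection defines a homomorphism $W(\mathfrak g)_q\to\Omega^*(P)$.
Passing to basic elements, we get
$$\Delta_*:H^*(W(\mathfrak g,H)_q)\to H^*(P/H;\R). \leqno{(4.1)}$$
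This is the characteristic homomorphism of Kamber and Tondeur \cite{KT} for
the pullback of $P$ to $P/H$, with its tautological $H$-reduction.

\stm{4.1 Theorem}{Let $G$ be compact and connected, and let $q\geq1$. There
is a foliated $G$-bundle $P\to M$, of codimension $q$, for which (4.1) is
injective for every closed subgroup $H$. If $q\geq2$, then $M$ may be chosen
closed.}

\pf Give $BG$ a CW structure of finite type. To its $2q$-skeleton attach a
set of $(2q+1)$-cells of $BG$ whose boundaries form a basis of the rational
cellular boundaries. For the resulting finite complex $X$, the Chern--Weil
homomorphism identifies $H^*(X;\R)$ with the algebra $I(G)_q$ of invariant
polynomials modulo those of degree greater than $q$.

By Theorem 3.2, the universal bundle over $X$ underlies a
$\Gamma_\R$-structure. Let $C$ be a compact smooth domain in a Euclidean
space which is homotopy equivalent to $X$. For $q=1$, pull the structure back
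to the interior of $C$, and let $M$ be its graph, chosen as a tubular
neighborhood. For $q\geq2$, let $M$ be the product of $T^q$ and the double of
$C$. Pull the structure back by the projection and the folding map onto $C$,
and apply Proposition 3.3.

In both cases we obtain a foliated bundle $P\to M$ and an open subset
$M_0\subset M$ for which the Chern--Weil map $I(G)_q\to H^*(M_0;\R)$ is
bijective. Put $P_0=P|_{M_0}$.

Filter $W(\mathfrak g,H)_q$ by twice the polynomial degree, and
$\Omega^*(P_0/H)$ by the horizontal degree over $M_0$. The Weil homomorphism
preserves these filtrations. On the second pages of the spectral sequences
(see \cite{KT}) it induces
$$I(G)_q\otimes H^*(\mathfrak g,H)\to H^*(M_0;\R)\otimes H^*(G/H;\R).$$
On the first factor this is the Chern--Weil map. On the second it is induced
by the inclusion of the invariant forms, and is bijective because $G$ is
compact and connected. Hence $\Delta_*$, followed by restriction to $P_0/H$,
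is an isomorphism. Q.e.d.

\section{The transversally holomorphic case}

Lemma 3.1 depends on partitions of unity, so here we need other spaces $Z$
and $Z'$. Let $K_0$ be a maximal compact subgroup of the complex Lie group
$G$. Its complexification maps holomorphically to $G$ by a homotopy
equivalence. So we may assume that $G=K_0^\C$.

Let $T=\R^r/\Z^r$ be a maximal torus of $K_0$, with normalizer $N_0$. Then
$\C^r/\Z^r\subset G$, and
$$K=U(q)\times K_0,\qquad N=(T^q\rtimes\Sigma_q)\times N_0.$$
Put $I=\{1,\dots,q\}$ and $V=\Q^q\oplus\Q^r$. For $\sigma\subset I$, let
$\Lambda_\sigma=\Z^\sigma\oplus\Z^r\subset V$. Let $S_\sigma\subset GL(V)$ be
the pointwise stabilizer of $\Lambda_\sigma$, with the discrete topology. For
$\sigma\subset\tau\subset I$, define
$$A_{\sigma\tau}=(V/\Lambda_\sigma)\rtimes S_\tau,\qquad
A'_{\sigma\tau}=((V\otimes\R)/\Lambda_\sigma)\rtimes S_\tau.
\leqno{(5.1)}$$
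The first group is discrete. In the second, the translations have their usual
topology.

Both groups act affinely on $\C^{q+r}/\Lambda_\sigma$. Write its points as
$(w,t)$, with $t\in\C^r/\Z^r$. Put $z_i=\exp(2\pi\sqrt{-1}\,w_i)$ for
$i\in\sigma$, and $w'=(w_j)_{j\notin\sigma}$. Since
$S_\tau\subset S_\sigma$, each element acts by
$$z_i\mapsto z_i\exp(2\pi\sqrt{-1}\,l_i(w')),\qquad w'\mapsto l'(w'),\qquad
t\mapsto t+l''(w'), \leqno{(5.2)}$$
where $l_i,l',l''$ are affine and $l'$ is invertible.

Let $U_\sigma=\C^q$, with the coordinates $(z_i,w')$. The formulas (5.2)
remain holomorphic where some $z_i$ vanish. If we read the last one as a left
translation of $G$, they define an action on $U_\sigma\times G$ by maps of
the form (1.1).

Order the pairs $\sigma\subset\tau$ by
$$(\sigma,\tau)\leq(\sigma',\tau')\quad\Longleftrightarrow\quad
\sigma\subset\sigma'\subset\tau'\subset\tau.$$
In this situation there is a natural homomorphism
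$A_{\sigma\tau}\to A_{\sigma'\tau'}$. Exponentiating the coordinates indexed
by $\sigma'\setminus\sigma$ gives a local biholomorphism
$e:U_\sigma\to U_{\sigma'}$, and $e\times\mathrm{id}_G$ is equivariant for
this homomorphism. The same holds for the groups $A'$.

Let ${\cal C}_0$ be the topological category whose objects are the triples
$(\sigma,\tau,z)$, $z\in U_\sigma$. For $(\sigma,\tau)\leq(\sigma',\tau')$, a
morphism $(\sigma,\tau,z)\to(\sigma',\tau',z')$ is an element
$a\in A_{\sigma'\tau'}$ with $a\,e(z)=z'$. We identify it with the bundle map
$a\circ(e\times\mathrm{id}_G)$.

Next we adjoin the finite group $\Pi=\pi_0N=\Sigma_q\times N_0/T$. There is a
finite subgroup of $N_0$ which meets every component \cite{Ti}. Together with
the torsion of $T$, it generates a group $N_1$ with $N_1\cap T=\Q^r/\Z^r$.
The group $\Sigma_q\times N_1$ acts on our bundles, by permuting coordinates
and indices and by left translation on $G$. It commutes with the maps $e$,
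and it permutes the groups (5.1) by conjugation.

Define ${\cal C}$ to have the same objects as ${\cal C}_0$. A morphism
consists of an element $s\in\Pi$ and a bundle map which is the composite of a
lift of $s$ to $\Sigma_q\times N_1$ with a morphism of ${\cal C}_0$. The
choice of the lift does not matter, because
$\Q^r/\Z^r\subset A_{\sigma\tau}$. The functor ${\cal C}\to\Pi$ defines a
$\Pi$-covering of $B{\cal C}$, homotopy equivalent to $B{\cal C}_0$. Define
${\cal C}'_0$ and ${\cal C}'$ in the same way from the groups
$A'_{\sigma\tau}$.

Taking the germ of a bundle map is a continuous functor
${\cal C}\to\Gamma_\C$, since the groups $A_{\sigma\tau}$ are discrete. Its
composite with $\Gamma_\C\to L$ extends to a continuous functor
${\cal C}'\to L$, given again by the derivative on the base and the value in
$G$. Finally, $S_I=1$, so the automorphism group of the object $(I,I,0)$ of
${\cal C}'$ is $N$, and it is mapped to $L$ by the inclusion. Thus we have
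maps
$$B{\cal C}\to B{\cal C}'\leftarrow BN \leqno{(5.3)}$$
over $BL$, which satisfy condition i) of Proposition 2.1.

For condition ii) we need the following known fact. If $R$ is a nontrivial
irreducible algebraic representation of $GL_m$ over $\Q$, then
$$H_*(GL(m,\Q);R)=0. \leqno{(5.4)}$$
If $R$ is a power of the determinant, this holds because a central element
acts by a scalar different from $1$. Otherwise, $R$ is irreducible and
nontrivial under $SL_m$. By the theorem of Blasius, Franke and Grunewald
\cite{BFG}, the cohomology of $SL(m,\Z[1/d])$ with such coefficients vanishes
in any fixed degree, once $d$ has enough prime factors. Dualizing and passing
to the limit gives $H_*(SL(m,\Q);R)=0$. Then (5.4) follows from the
Hochschild--Serre spectral sequence.

\stm{5.1 Lemma}{Let $\tau\subset I$ and $m=q-|\tau|$. Then
$H_i(BA'_{\tau\tau},BA_{\tau\tau};\Z)=0$ for $i\leq2m+1$.}

\pf The groups $V\rtimes S_\tau$ and $(V\otimes\R)\rtimes S_\tau$ are
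compatible central extensions of $A_{\tau\tau}$ and $A'_{\tau\tau}$ by
$\Lambda_\tau$. Hence our pair fibers over $K(\Lambda_\tau,2)$. Since
$V\otimes\R$ is contractible, the fiber is the pair defined by the projection
$B(V\rtimes S_\tau)\to BS_\tau$. It is enough to prove the vanishing for this
fiber.

Its integral homology is built from the groups $H_a(S_\tau;\Lambda^bV)$,
$b\geq1$, so it is a rational vector space. The projection has a section.
Therefore we only have to show that
$$H_i(V\rtimes S_\tau;\Q)\to H_i(S_\tau;\Q) \leqno{(5.5)}$$
is bijective for $i\leq2m$. This is clear if $m=0$, so let $m\geq1$.

Write $V=E\oplus\mathfrak z$, where $\mathfrak z=\Lambda_\tau\otimes\Q$ and
$\dim E=m$. Then
$$S_\tau=\mathrm{Hom}(E,\mathfrak z)\rtimes GL(E),\qquad
V\rtimes S_\tau={\cal N}\rtimes GL(E).$$
Here ${\cal N}$ is the rational nilpotent group with the Lie algebra
$$\mathfrak n=E\oplus\mathrm{Hom}(E,\mathfrak z)\oplus\mathfrak z,\qquad
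[l,x]=l(x)\quad(l\in\mathrm{Hom}(E,\mathfrak z),\ x\in E),$$
the other brackets being zero. The scalars of $GL(E)$ act by a nontrivial
character on $\Lambda^b\mathrm{Hom}(E,\mathfrak z)$ for $b\geq1$. Hence
$S_\tau\to GL(E)$ is a rational homology isomorphism.

There is a natural isomorphism $H_*({\cal N};\Q)=H_*(\mathfrak n)$
\cite{Pk}. We compute its invariant part by the usual argument of
Gelfand--Fuks theory \cite{Fk}. The cochains of $\mathfrak n$ are
$$\Lambda E^*\otimes\Lambda(E\otimes\mathfrak z^*)\otimes
\Lambda\mathfrak z^*.$$
An invariant of $GL(E)$ has the same degree $j$ in the first two factors. By
the Cauchy formula
$$\Lambda^j(E\otimes\mathfrak z^*)=\bigoplus_{|\lambda|=j}
{\bf S}_\lambda E\otimes{\bf S}_{\lambda'}\mathfrak z^*,$$
the invariants in $\Lambda^jE^*\otimes\Lambda^j(E\otimes\mathfrak z^*)$ form
a copy of $\mathrm{Sym}^j\mathfrak z^*$ for $j\leq m$, and vanish for $j>m$.

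For $0\neq y\in\mathfrak z^*$, the $2$-form $dy$ is invariant and has rank
$2m$, so $(dy)^j\neq0$ for $j\leq m$. Since $\mathrm{Sym}^j\mathfrak z^*$ is
irreducible under $GL(\mathfrak z)$, the products of the forms $dy$ span
these invariants. Thus the invariant cochains form the truncated Weil algebra
$W(\mathfrak z)_m$ of the abelian Lie algebra $\mathfrak z$. The full Weil
algebra is acyclic, and the ideal which we divide out begins in degree
$2m+2$. So $W(\mathfrak z)_m$ has no cohomology in the degrees $1,\dots,2m$.

By complete reducibility, $H_b({\cal N};\Q)$ is a sum of nontrivial
irreducible algebraic representations of $GL(E)$ for $1\leq b\leq2m$. By
(5.4) and the Hochschild--Serre spectral sequence,
$V\rtimes S_\tau\to GL(E)$ induces a bijection on rational homology up to
degree $2m$. Hence so does (5.5). Q.e.d.

\stm{5.2 Lemma}{$H_i(B{\cal C}',B{\cal C};\Z)=0$ for $i\leq2q+1$.}

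\pf By the spectral sequence of a covering, it is enough to prove this for
the pair $(B{\cal C}'_0,B{\cal C}_0)$. The spaces $U_\sigma$ are
contractible. So $B{\cal C}_0$ is the homotopy colimit of the spaces
$BA_{\sigma\tau}$ over the ordered set of pairs (cf.\ \cite{Tm}), and
likewise for $B{\cal C}'_0$.

This ordered set is opposite to the set of faces of the cube $[0,1]^I$. The
pair $(\sigma,\tau)$ corresponds to the face on which $t_i=1$ for
$i\in\sigma$ and $t_i=0$ for $i\notin\tau$. The homotopy colimit is therefore
glued from the pieces $[0,1]^{\tau\setminus\sigma}\times BA_{\sigma\tau}$.
Filter it by $|\tau|$.

For a fixed $\tau$, the homomorphism $A_{\sigma\tau}\to A_{\tau\tau}$ is a
central extension by $\Z^{\tau\setminus\sigma}$. Hence $BA_{\sigma\tau}$ is a
fiber product of principal circle bundles over $BA_{\tau\tau}$, one for each
$i\in\tau\setminus\sigma$. The $i$-th circle is collapsed where $t_i=1$, and
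the faces $t_i=0$ belong to the preceding stage of the filtration. So the
summand of the filtration quotient which corresponds to $\tau$ is the Thom
space of a sum of $|\tau|$ complex line bundles over $BA_{\tau\tau}$.

The same description holds for ${\cal C}'_0$, and its line bundles pull back
to those of ${\cal C}_0$. By the Thom isomorphism, $\tau$ contributes to the
relative homology in degree $i$ the group
$$H_{i-2|\tau|}(BA'_{\tau\tau},BA_{\tau\tau};\Z).$$
By Lemma 5.1, this is zero for $i\leq2|\tau|+2(q-|\tau|)+1=2q+1$. Q.e.d.

Proposition 2.1 now applies to (5.3), and we have proved

\stm{5.3 Theorem}{Let $X$ be a CW complex of dimension at most $2q+1$. Let
$Q\to X$ be a complex vector bundle of rank $q$, and let $P\to X$ be a
principal bundle whose structure group is a connected complex Lie group. Then
$X$ has a $\Gamma_\C$-structure with normal bundle $Q$ and underlying bundle
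$P$.}

This bound is also optimal. By Bott's theorem \cite{Bt}, a bundle $Q$ over
$\C P^{q+1}$ with $c_1(Q)\neq0$ is not the normal bundle of such a structure.

\section{The case of an open almost complex manifold}

A manifold is {\em open} if it has no compact component. An open manifold of
dimension $2n$ has the homotopy type of a complex of dimension at most
$2n-1=2(n-1)+1$. So Theorem 5.3 applies to it already in codimension $n-1$.

\stm{6.1 Theorem}{Let $(M,J)$ be an open almost complex manifold of dimension
$2n\geq4$. Let $D\subset TM$ be a complex line field, and let $P\to M$ be a
principal bundle whose structure group $G$ is a connected complex Lie group.
Then $(J,D)$ is homotopic to a pair $(J_1,D_1)$ such that

i) $J_1$ is integrable;

ii) $D_1$ is tangent to a nonsingular holomorphic foliation by curves;

iii) $P$ has a holomorphic structure on $(M,J_1)$, with a flat holomorphic
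connection along this foliation.}

\pf Apply Theorem 5.3 with $q=n-1$ and $Q=TM/D$. As the principal bundle take
the fiber product of the frame bundle of $D$ with $P$, whose group is
$\C^*\times G$. Let $Y$ be the graph of the resulting structure. Let $\hat Y$
be the total space of the foliated line bundle over $Y$ associated with the
factor $\C^*$.

The manifold $\hat Y$ has a transversally holomorphic foliation of complex
codimension $n$. Its transversal coordinates $(z,\zeta)\in\C^{n-1}\times\C$
change by
$$(z,\zeta)\mapsto(\varphi(z),\lambda(z)\zeta). \leqno{(6.1)}$$
It also carries a $G$-bundle $\hat P$, whose transition functions are locally
holomorphic functions of $z$. The normal bundle $\hat Q$ of this foliation
contains the line bundle $\hat D$ spanned by $\partial/\partial\zeta$.

Let $f_0:M\to\hat Y$ be the inclusion in the zero section. By construction,
$f_0^*\hat P\cong P$. Moreover, there is a complex isomorphism
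$\Phi_0:(TM,J)\to f_0^*\hat Q$ which maps $D$ onto $f_0^*\hat D$.

Since $M$ is open, the Gromov--Phillips theorem \cite{Ph} joins
$(f_0,\Phi_0)$, through real bundle isomorphisms $\Phi_t:TM\to f_t^*\hat Q$,
to a pair in which $\Phi_1$ is induced by $df_1$. Define $(J_t,D_t)$ by
pulling back the complex structure of $\hat Q$ and the line bundle $\hat D$
under $\Phi_t$.

The maps $(z,\zeta)\circ f_1$ are local charts of $M$, with the holomorphic
transition maps (6.1). In these charts $J_1$ is the standard complex
structure and $D_1$ is spanned by $\partial/\partial\zeta$. The transition
functions of $f_1^*\hat P\cong P$ are holomorphic and locally independent of
$\zeta$. This gives i), ii) and iii). Q.e.d.

An open manifold has a nowhere vanishing vector field, so a line field $D$
always exists. We may also take for $G$ a product of general linear groups.

\stm{6.2 Corollary}{Let $E_1,\dots,E_k$ be complex vector bundles over an
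open almost complex manifold $(M,J)$ of dimension at least $4$. Then $J$ is
homotopic to a complex structure for which all the $E_i$ admit holomorphic
structures. If $M$ has the homotopy type of a finite complex, we may require
in addition that every complex line bundle admit a holomorphic structure, and
that $H^{\rm even}(M;\Q)$ be spanned by Chern characters of holomorphic
vector bundles.}

\pf The first assertion is contained in Theorem 6.1. For the second, add to
the list finitely many line bundles whose Chern classes generate
$H^2(M;\Z)$, and finitely many bundles which generate $K^0(M)$. Then use
tensor products and duals of line bundles, and the isomorphism
$K^0(M)\otimes\Q\cong H^{\rm even}(M;\Q)$. Q.e.d.

The change of the complex structure cannot be avoided. For instance, let $M$
be the product of $\C$ and a compact complex torus of dimension $2$. A line
bundle on $M$ whose Chern class is not of type $(1,1)$ on the torus has no
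holomorphic structure for the product complex structure.

\end{document}
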